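\documentclass[aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\av}{\overline{\sum}}
\newcommand{\s}[1]{\mathsf{#1}}
\begin{document}

\title{Spectral Statistics: From the Two-Point Correlator to the Law of All Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The joint distribution of all $N$ eigenphases of a chaotic quantum map with local noise is determined. Up to an error $N^{-1+\delta}$ in total variation, it is proved to be a Coulomb gas whose pair interaction is fixed by the traces of the coarse-grained Perron-Frobenius operator. The noise acts only inside phase space cells, which may shrink as a power of Planck's constant. The level correlators of every order are obtained as well, with their non-universal oscillatory terms. The two-point case is the formula of Agam, Altshuler and Andreev.
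\end{abstract}
\maketitle

A random spectrum can be described in two ways. One is to calculate its correlation functions, one at a time. The other is to give the joint distribution of all the levels, which controls every bounded statistic at once, including those that involve the whole spectrum. For Dyson's circular unitary ensemble (CUE) both descriptions are available. For chaotic systems, whose classical dynamics produces deviations from the CUE, the theory has almost entirely followed the first. Here we obtain the second.

Building on results for disordered metals \cite{AS,AA}, Agam, Altshuler and Andreev \cite{AAA} proposed that the spectral determinant of the Perron-Frobenius (PF) operator governs both the smooth and the oscillatory part of the two-point correlator. Periodic orbit theory later gave a related formula \cite{BK}, the universal oscillatory terms \cite{Heusler}, and higher correlators \cite{Nagao}. These derivations are not proofs \cite{review}. Zirnbauer \cite{Zirnbauer} argued that a precise statement requires an average over noise that disappears in the classical limit. The rigorous results known to us for models with spatial structure concern smoothed statistics \cite{EK,smooth} or the universal limit of a few neighboring levels \cite{local}. As for the joint distribution, Jalabert, Pichard and Beenakker \cite{JPB} assumed that the levels of a metallic grain form a gas with a pair interaction, and inferred the interaction from the smooth correlator. The closest theorems are those of Figalli and Guionnet \cite{FG}, who describe the joint eigenvalue law of weakly coupled matrix models with a smooth density. The ensemble studied below is not a small perturbation of the CUE and has no density on the unitary group.

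Let $V$ be any unitary matrix of size $N=kn$, and let $\Pi_1,\dots,\Pi_k$ be orthogonal projections of rank $n$ that sum to the identity. They represent a quantum map and the cells of a partition of phase space. We consider
\begin{equation}
U=WV ,
\end{equation}
where $W$ is Haar distributed on the group ${\cal G}=U(n)^k$ of unitaries that commute with all the $\Pi_j$. The noise thus causes no transitions between cells. The coarse-grained PF operator and its traces are
\begin{equation}
P_{ij}=\frac1n\Tr(\Pi_iV\Pi_jV^\dagger),\qquad \theta_t=\Tr P^t .
\end{equation}
The matrix $P$ is doubly stochastic. Its mixing time $\tau$ is the least integer with $\|P^\tau-P_\infty\|\le1/2$, where all entries of $P_\infty$ equal $1/k$. We put $\theta_*=\inf_{t\ge1}\theta_t\le1$. Let $\mu$ be the joint law of the eigenphases $x_1,\dots,x_N$ of $U$, and let $p_t=\Tr U^t=\sum_je^{itx_j}$. The Coulomb gas in question is the probability measure
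\begin{equation}
d\nu\propto\prod_{i<j}|e^{ix_i}-e^{ix_j}|^2\,
\exp\Big[\sum_{t\ge1}\Big(1-\frac1{\theta_t}\Big)\frac{|p_t|^2}{t}\Big]\prod_jdx_j .
\label{gas}
\end{equation}
Since $|p_t|^2=\sum_{i,j}\cos t(x_i-x_j)$, the last factor is a smooth pair interaction.

Our main result is the following. {\it For every $\delta>0$ there is $c>0$ such that, for all large $N$ and all $V$ and $\Pi_j$ with $k,\tau,1/\theta_*\le N^c$,}
\begin{equation}
\|\mu-\nu\|_{TV}\le N^{-1+\delta}.
\label{main}
\end{equation}
Here $\|\cdot\|_{TV}$ is the total mass of the absolute value of a measure. Positivity of the $\theta_t$ is needed for a density to exist: if $\theta_t=0$, no itinerary of cells closes after $t$ steps, and $p_t$ vanishes identically.

The proof also gives the correlation functions, to an accuracy beyond that implied by (\ref{main}). Let $R_r$ be the density of $r$-tuples of distinct levels with respect to $\prod dx_i/2\pi$. We remove the mean density by setting $R_r^\circ=\sum_{I\subset\{1,\dots,r\}}(-N)^{r-|I|}R_{|I|}(x_I)$. For a function $h$ on the circle, let $\Phi_x[h]$ be the determinant of the $r\times r$ matrix with entries
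\begin{equation}
h'(x_i)\quad(i=j),\qquad
\frac{\sin\frac12[N(x_i-x_j)+h(x_i)-h(x_j)]}{\sin\frac12(x_i-x_j)}\quad(i\ne j).
\label{kernel}
\end{equation}
It is a finite sum of polynomials in the $h'(x_i)$, multiplied by exponentials $\exp[i\sum\epsilon_ih(x_i)]$ with $\epsilon_i\in\{0,\pm1\}$. Let $\langle\cdots\rangle$ be the centered Gaussian average with covariance
\begin{equation}
\langle h(x)h(y)\rangle=2\ln|\zeta(e^{i(x-y)})|,\qquad
\zeta(z)=\frac{1-z}{\det(1-zP)}=\exp\sum_{t\ge1}(\theta_t-1)\frac{z^t}{t}.
\label{cov}
\end{equation}
The average is evaluated by Wick's rule, so the covariance need not be positive. {\it Under the same conditions, with $c$ depending also on $r$,}
\begin{equation}
R_r^\circ(x_1,\dots,x_r)=\langle\Phi_x[h]\rangle ,
\label{corr}
\end{equation}
{\it up to an error of total mass $N^{-1+\delta}$ on the set where the $x_i$ are separated by any fixed distance. For $r=2$ no separation is needed.}

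The main step is to show that the spectrum hardly changes when $U$ undergoes a short Brownian motion on the full unitary group. Most directions of this motion leave the support of $U$. However, the spectrum is blind to conjugation, and we shall write every direction as a noise direction plus a conjugation. This allows an integration by parts of the kind used in Malliavin calculus \cite{Malliavin}. Once Brownian motion is available, a character expansion shows that the density of $\mu$ relative to the CUE depends only on the first few traces, and their law can be calculated.

By a subsequence argument it suffices to treat sequences along which $k$, $\tau$ and $1/\theta_*$ are at most $N^{o(1)}$. Fix a small $a>0$, put $T=\lceil N^a\rceil$, and fix an odd integer $m\ge3/a$. We write $A\lesssim B$ for $|A|\le N^{o(1)}B$. The letter $C$ denotes absolute constants, independent of $a$ and $m$. A quantity is negligible if it is smaller than every power of $N$. For instance, $P^{\ell-1}-P_\infty$ is negligible for $\ell=\lceil\tau\ln^2N\rceil\lesssim1$. We shall prove (\ref{main}) with $T^C/N$ on the right-hand side, which is enough because $a$ is arbitrary.

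We begin with estimates on traces. A word $w$ is a product of factors $U$, $U^\dagger$ and cell operators $\sum c_j\Pi_j$ with $|c_j|\le1$. Its length $L$ is the number of factors $U^{\pm1}$, and its degree $d$ is the sum of their exponents. Unless stated otherwise, $L\le T^C$ and the number of cell operators is bounded in terms of $m$. We write $\tr=N^{-1}\Tr$ and $w(t)=U^twU^{-t}$. A word of degree zero is a product of cell operators $c(t)$ at various times $t$.

A function on ${\cal G}$ that is 1-Lipschitz in the Hilbert-Schmidt (HS) metric deviates from its mean by more than $u$ with probability at most $2e^{-nu^2/C}$ \cite{Meckes}. Hence $\Tr w$ has sub-Gaussian fluctuations on the scale $L\sqrt k\lesssim L$. Its mean vanishes if $d\ne0$, because $U$ and $e^{i\varphi}U$ have the same law.

For Hermitian $X$, let $\partial_X$ be the derivative along $U\to e^{isX}U$. Let $\mathfrak g$ be the space of Hermitian matrices commuting with the $\Pi_j$. A cut of $w$ is a factorization $w=w_1w_2$ just before a factor $U$, with sign $+$, or just after a factor $U^\dagger$, with sign $-$. Then $\partial_Xw=i\sum_{\rm cuts}\pm w_1Xw_2$. Invariance of Haar measure gives the Schwinger-Dyson equation
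\begin{equation}
\sum_j\sum_{\rm cuts}\pm\E[\Tr(\Pi_jw_1)\Tr(\Pi_jw_2)\,\psi]
=i\sum_X\E[\Tr(Xw)\,\partial_X\psi]
\label{SD}
\end{equation}
for any smooth $\psi$, where $X$ runs over an orthonormal basis of $\mathfrak g$. On the right one uses $\sum_X\Tr(XA)\Tr(XB)=\sum_j\Tr(\Pi_jA\Pi_jB)$.

Let $x$ and $y$ have degree zero, with the times of $x$ at most $0$ and those of $y$ at least $1$. Apply (\ref{SD}) to $w=yx$ with $\psi=1$. Only the cuts at the two ends of $y$ produce pieces of degree zero, and every other cut contributes $O(T^C)$. With $[y]_j=n^{-1}\E\Tr\Pi_jy$, this yields
\begin{equation}
\E\tr xy=k^{-1}\sum_j[x]_j[y]_j+O(T^C/N^2).
\label{markov}
\end{equation}
The choice $x=\Pi_i(-1)=V^\dagger\Pi_iV$ shows that $[y(1)]=P[y]+O(T^C/N^2)$. We iterate this relation. Since $[\Pi_j(1)]_i=P_{ij}$, it gives
\begin{equation}
k\sum_j\E\tr\Pi_j\Pi_j(t)=\theta_{|t|}+O(T^C/N^2).
\label{return}
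\end{equation}
It also shows that $[y]$ is nearly constant when the times of $y$ are at least $\ell$. Consequently, whenever all times of $x$ precede all times of $y$ by at least $\ell$,
\begin{equation}
\E\tr xy=\E\tr x\;\E\tr y+O(T^C/N^2).
\label{fact}
\end{equation}

We need one more estimate, for a word followed by a long free evolution. Let $w=xU^d$ have degree $d$ and length at most $L$, where $L\ge\ell$, and put $\eta(w)=\E\tr x$. For $100L\le t\le T^C$ we claim that
\begin{equation}
\E|\Tr U^tw|^2-\sum_{|s|\le t/2-5L}\E\tr(wU^sw^\dagger U^{-s})\lesssim L|\eta(w)|+T^C/N .
\label{long}
\end{equation}
Put $t'=\lfloor t/2\rfloor$ and apply (\ref{SD}) to $v=U^{t'}wU^{t-t'}$ with $\psi=\Tr v^\dagger$. The first cut of $v$ gives $n\E|\Tr v|^2$. All its other cuts produce two pieces of positive degree and contribute $O(T^C)$. After division by $n$, the cuts in the two long runs of $v^\dagger$ give the terms
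\[
k\sum_j\E\tr\big[\Pi_j\,x(t')\,\Pi_j(t+d)\,x^\dagger(t'+s)\big],\qquad -t'<s\le t-t' .
\]
For $|s|\le t/2-5L$, the two projections are the earliest and the latest factor and are well separated from the rest. By cyclicity and (\ref{fact}), the term equals $\E\tr xx^\dagger(s)=\E\tr(wU^sw^\dagger U^{-s})$ up to the error in (\ref{fact}). There remain $O(L)$ terms, which come from the other values of $s$ and from cuts inside $w^\dagger$. In each of them, every factor other than $x(t')$ lies within $7L$ of time $0$ or of time $t$, and each of these two groups is cyclically consecutive. Two applications of (\ref{fact}) then extract the factor $\eta(w)$. This proves (\ref{long}).

We now decompose an arbitrary direction into noise and conjugation. Operators on the space of matrices are written in sans serif, with operator norm $\|\cdot\|$ and HS norm $\|\cdot\|_2$. For matrices, $\|\cdot\|$ is the HS norm. Put $\Ad w:X\mapsto wXw^\dagger$, so that $\Tr\Ad w=|\Tr w|^2$, and put $\s U=\Ad U$. The directions generated by conjugation form the range of $1-\s U$. Let
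\[
Z=\sum_je^{2\pi ij/k}\Pi_j,\qquad \s E=\sum_{b=1}^{k-1}\Ad Z^b .
\]
Then $(1+\s E)/k$ is the orthogonal projection onto the block diagonal matrices. Let $\s Q_0,\s Q_1,\s Q_2$ be the averages of $\s U^t$ over $L\le t<2L$, for $L=T,\,T^5,\,T^{12}$ respectively. Define
\begin{equation}
\s B=(\s Q_0\s E)^m,\qquad \s K=\s Q_2\s B\s Q_1,\qquad
\s R_0=(1+\s E)\sum_{j<m}(-\s Q_0\s E)^j\s Q_1 .
\end{equation}
Each $1-\s Q_i$ is divisible by $1-\s U$. Modulo the range of $1-\s U$ we may therefore replace the leading factor $1+\s E$ by $1+\s Q_0\s E$. The sum then telescopes to $(1+\s B)\s Q_1$, which is equivalent to $1+\s K$. Thus
\begin{equation}
1+\s K=\s R_0+(1-\s U)\s R_0' .
\label{dec0}
\end{equation}
Both $\s R_0$ and $\s R_0'$ are real combinations, with total weight at most $T^C$, of operators $\Ad w$ in which $w$ is a product of factors $U$ and $Z$. The absence of $U^\dagger$ from these words will be essential.

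To invert $1+\s K$, we show that $\s K$ is close to an explicit operator of low rank. Write $\s B=\av\Ad w$, where
\[
w=U^{t_1}Z^{b_1}\cdots U^{t_m}Z^{b_m}=xU^{s_m},\qquad
x=Z^{b_1}(s_1)\cdots Z^{b_m}(s_m),\qquad s_j=t_1+\dots+t_j .
\]
The symbol $\av$ averages over $T\le t_j<2T$ and sums over $1\le b_j<k$. Its total weight is at most $k^m\lesssim1$. For two such words, $\eta(w^\dagger w')=\E\tr x^\dagger x'$, and the times in $x^\dagger x'$ first decrease and then increase. If some $s_j'$ is at distance at least $\ell$ from all the $s_i$, then (\ref{fact}) extracts the factor $\tr Z^{b_j'}=0$, so that $\eta=O(T^C/N^2)$. The fraction of pairs with no such $s_j'$ is at most $(2m\ell/T)^m\lesssim N^{-3}$. Since $|\E\Tr w^\dagger w'|\le N|\eta|$, and the variance of this trace is $\lesssim T^2$, we obtain
\begin{equation}
\av\,|\eta(w^\dagger w')|\lesssim T^C/N^2,\qquad
\E\|\s B\|_2^2=\av\,\E|\Tr w^\dagger w'|^2\lesssim T^2 .
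\label{HS}
\end{equation}

Next, $\|\s B\s Q_1\|_2^2$ is an average of $\Tr\s U^t\s B^\dagger\s B=\av|\Tr U^tw^\dagger w'|^2$ over $|t|<T^5$, with weights at most $T^{-5}$. This quantity is even in $t$ and at most $\|\s B\|_2^2$, so the terms with $|t|<400mT$ contribute $\lesssim T^{-2}$ to the mean. To the other terms we apply (\ref{long}) and (\ref{HS}). With the unit vectors $e_s=U^s/\sqrt N$, the summands in (\ref{long}) add up to the nonnegative numbers $\E\|\s Be_s\|^2$. Hence
\begin{equation}
\E\|\s B\s Q_1\|_2^2\le\sum_{|s|\le T^5}\E\|\s Be_s\|^2+N^{o(1)}T^{-2}.
\label{bessel}
\end{equation}
Let $\s P=\sum_{|s|\le T^5}|e_s\rangle\langle e_s|$. The overlaps of the $e_s$ are $\tr U^{s'-s}$. Outside an event of negligible probability, the nonzero eigenvalues of $\s P$ are therefore $1+O(T^C/N)$. Also $\s Q_1\s P=\s P$, so that $(\s Q_1-\s P)(\s Q_1-\s P)^\dagger=\s Q_1\s Q_1^\dagger-2\s P+\s P^2$. Thus (\ref{bessel}) implies
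\begin{equation}
\E\|\s B(\s Q_1-\s P)\|_2^2\lesssim T^{-2}.
\label{high}
\end{equation}

It remains to calculate $\s Q_2\s Be_s$. We have $(\Ad w)e_s=ye_s$ with $y=xx^\dagger(s)$. By (\ref{fact}), $y^\dagger(t)$ and $y(t')$ factorize except for a fraction $\lesssim T^{-7}$ of the pairs of times in $\s Q_2$. So $\E\|\s Q_2(ye_s)-(\E\tr y)e_s\|^2\lesssim T^{-7}$. If $|s|<\ell$, the word $y$ consists of $m$ well separated pairs $Z^{b_j}(s_j)$, $Z^{-b_j}(s_j+s)$. Equations (\ref{fact}) and (\ref{return}) then give
\[
\av\,\E\tr y=(\theta_{|s|}-1)^m+O(T^C/N^2).
\]
The same holds for $|s|\ge\ell$, because the earliest factor of $y$ is then isolated and $\theta_{|s|}-1$ is negligible. Summing over $s$ and using (\ref{high}), we find
\begin{equation}
\E\Big\|\s K-\sum_{|s|\le T^5}(\theta_{|s|}-1)^m|e_s\rangle\langle e_s|\Big\|^2\lesssim T^{-2}.
\end{equation}
The coefficients are at least $\theta_*-1$. Hence the smallest singular value $\sigma$ of $\s A=1+\s K$ exceeds $\theta_*/2$ with probability at least $1/2$. As $\sigma$ is $T^C$-Lipschitz on ${\cal G}$, the event $\sigma<\theta_*/4$ has negligible probability.

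Put $\kappa=1+k^m\ge\|\s A\|$. For an integer $J$ we use the polynomial approximate inverse
\[
\s G=\kappa^{-2}\s A^\dagger\sum_{j<J}(1-\kappa^{-2}\s A\s A^\dagger)^j .
\]
Multiplying (\ref{dec0}) on the right by $1-\s K\s G$ gives the required decomposition,
\begin{equation}
1=\s R+(1-\s U)\s R'+\rho,\qquad \rho=-\s K(1-\kappa^{-2}\s A\s A^\dagger)^J ,
\label{dec}
\end{equation}
where $\s R=\s R_0(1-\s K\s G)$ and $\s R'=\s R_0'(1-\s K\s G)$. All these operators preserve Hermiticity, and $\s R$ takes Hermitian matrices into $\mathfrak g$. We always have $\|\s R\|\le JT^C$ and $\|\rho\|\le\kappa$. When $\sigma\ge\theta_*/8$, we have $\|\rho\|\le\kappa e^{-J/T}$.

We turn to the integration by parts. Let $F$ be a smooth class function on $U(N)$, and $Y$ its gradient, so that $\partial_XF=\Tr XY$. Let $\s HX=\partial_XY$. Then $\Delta F=\Tr\s H$ is the Laplacian of $F$. Invariance under conjugation means that $Y$ is orthogonal to the range of $1-\s U$, and that $\s H(1-\s U)=-i\,\ad_Y$, where $\ad_YX=[Y,X]$. By (\ref{dec}),
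\[
\Delta F=\Tr\s R\s H-i\Tr(\ad_Y\s R')+\Tr\s H\rho .
\]
For any Lipschitz weight $\omega$ on ${\cal G}$, the divergence of the vector field $\omega\s RY$ has zero mean. Therefore
\begin{equation}
\E[\omega\Delta F]=-\E\langle\s R^\dagger\nabla_{\cal G}\omega+\omega\Xi,\,Y\rangle+\E[\omega\Tr\s H\rho],
\label{IBP}
\end{equation}
where the matrix $\Xi$, which does not depend on $F$, is defined by
\[
\langle\Xi,Y\rangle=\sum_X\langle X,(\partial_X\s R)Y\rangle+i\Tr(\ad_Y\s R'),
\]
the sum being again over a basis of $\mathfrak g$.

Since $\partial_X\s U=i\,\ad_X\s U$, the right-hand side is a sum of terms $\Tr(\s L\,\ad_{Y'})$ in which $Y'$ is linear in $Y$. Here $\s L$ is $\s R'$, or the part of $\s R$ that stands to the left of the differentiated factor. Each $\s L$ splits into pieces of two kinds. The first kind is $\Ad w$ for a word in $U$ and $Z$, and then
\[
\Tr(\Ad w\;\ad_{Y'})=\Tr(wY')\Tr w^\dagger-\Tr w\,\Tr(Y'w^\dagger).
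\]
This vanishes if $w$ is a power of $Z$. Otherwise $w$ has positive degree, and we use the bound $2\sqrt N|\Tr w|\,\|Y'\|$. The second kind contains a full factor $\s K$. For it we use $\|\s K\|_2\le\|\s B\|_2$ and $\|\ad_{Y'}\|_2\le\sqrt{2N}\|Y'\|$. Adding up,
\begin{equation}
\|\Xi\|\le\sqrt N\,J^2T^C\xi,\qquad \xi=\|\s B\|_2+\max|\Tr w| ,
\label{score}
\end{equation}
where the maximum is over the polynomially many words of positive degree that occur. The function $\|\s B\|_2$ is $T^C\sqrt N$-Lipschitz. By (\ref{HS}) and concentration, $\xi\le T^C$ outside an event of negligible probability.

We apply (\ref{IBP}) twice. Let $F$ be any continuous class function with $|F|\le1$, and let $F_s=e^{s\Delta/N}F$. Since $U(N)$ has nonnegative Ricci curvature, $\|\nabla F_s\|\le\sqrt{N/s}$ \cite{BGL}. The semigroup commutes with $\partial_X$, so derivatives of order $j$ are bounded by $(jN/s)^{j/2}$.

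First take for $\omega$ a $T^C$-Lipschitz cutoff that equals $1$ for $\sigma\ge\theta_*/4$ and $0$ for $\sigma\le\theta_*/8$. Choose $J=\lceil T^2(1+|\ln s|)\rceil$. For $s\le1$, Eqs.~(\ref{IBP}) and (\ref{score}) give $|\E\omega\Delta F_s|\le N^C(1+|\ln s|)^2s^{-1/2}$, which is integrable at $s=0$. Given any fixed $D\ge2$, we can thus choose a negative power $s_0$ of $N$ such that
\begin{equation}
|\E F-\E F_{s_0}|\le N^{-D}.
\label{tiny}
\end{equation}

Second, take $J=T^2$, and let $\omega$ be a polynomial in $W$ and $\overline W$ of degree $\lesssim T^C$, bounded by a power of $N$. For $s\ge s_0$, all terms that contain $\rho$ are negligible. By (\ref{dec}), $Y=\s R^\dagger\nabla_{\cal G}F_s+\rho^\dagger Y$, so we can integrate by parts once more. Up to a negligible error,
\begin{equation}
\E[\omega\,\Delta F_s/N]=\E[\omega'F_s],\qquad
\omega'=N^{-1}{\rm div}_{\cal G}\,\s R(\s R^\dagger\nabla_{\cal G}\omega+\omega\Xi).
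\label{iter}
\end{equation}
The new weight is again a polynomial bounded by a power of $N$, and its degree is larger by at most $T^C$. On polynomials of degree $L\le n$, the Casimir eigenvalues of ${\cal G}$ are at most $L^2+nL\le2nL$. On such polynomials the gradient, and by duality the divergence, have $L^2$ norm at most $\sqrt{2nL}$. With (\ref{score}) this gives $\|\omega'\|_{L^2}\le T^{C_1}\|\omega\|_{L^2}$ up to a negligible term, where $C_1$ is absolute. Equation (\ref{iter}) also holds with $F_s$ replaced by $(\Delta/N)^iF_s$. Iterating it from $\omega=1$, we get $\E(\Delta/N)^jF_s\lesssim T^{C_1j}$ for each fixed $j$.

Put $\varepsilon=T^{-C_1-1}$. Integrating the last bound over $j$ time variables in $[0,\varepsilon]$ gives $\E(1-e^{\varepsilon\Delta/N})^jF_{s_0}\lesssim T^{-j}$. Choose $j>D/a$, and let $\mu_s$ be the spectral law after Brownian motion for time $s$. Together with (\ref{tiny}), we have shown that
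\begin{equation}
\Big\|\mu-\sum_{i=1}^j(-1)^{i+1}\binom ji\mu_{s_0+i\varepsilon}\Big\|_{TV}\le2N^{-D}.
\label{reverse}
\end{equation}
This extrapolation is a form of the reverse heat flow of Ref.~\cite{EPRSY}, where it was applied to matrices whose entries have smooth densities.

We now expand $\mu_s$, for $s\ge\varepsilon$, in the characters $\chi_\lambda$ of $U(N)$. Let $\Omega$ be the event that $|p_t|\le tT$ for all $t\ge1$. Its complement has negligible probability, by concentration for $t\le N$ and trivially for $t>N$. After discarding the complement, the density of $\mu_s$ relative to the CUE is
\begin{equation}
\sum_\lambda e^{-sC_\lambda/N}\,\E[1_\Omega\chi_\lambda(U)]\;\overline{\chi_\lambda},\qquad
C_\lambda=\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j).
\label{char}
\end{equation}
By phase invariance, only highest weights with $\sum\lambda_i=0$ contribute. For these $C_\lambda\ge N|\lambda|/2$, where $|\lambda|=\sum|\lambda_i|$.

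Let $\gamma$ be the law of independent circular complex Gaussians $p_t$ with $\E|p_t|^2=t$. Give $p_t$ and $\bar p_t$ the weight $t$. If $\alpha$ and $\beta$ are the partitions formed by the positive and negative parts of $\lambda$, Koike's formula \cite{Koike} and the dual Cauchy identity give
\[
\chi_\lambda=\exp\Big(-\sum_tt\,\partial_{p_t}\partial_{\bar p_t}\Big)\,s_\alpha(p)\,s_\beta(\bar p),
\]
with $s_\alpha,s_\beta$ the Schur functions. The characters are therefore Wick polynomials of weight $|\lambda|$, and they form part of an orthonormal basis of $L^2(\gamma)$. Mehler's formula for the sum over the whole basis gives, for $0<u<1$,
\begin{equation}
\sum_\lambda u^{|\lambda|}|\chi_\lambda|^2\le\prod_{t\ge1}\frac1{1-u^{2t}}\exp\frac{2u^t|p_t|^2}{t(1+u^t)} .
\end{equation}
For $u=e^{-\varepsilon/2}$, this is at most $\exp(CT^2/\varepsilon^2)$ on $\Omega$. Put $M=\lceil T^3/\varepsilon^3\rceil\le T^C$. The terms of (\ref{char}) with $|\lambda|>M$ have squared $L^2$ norm at most $\exp(CT^2/\varepsilon^2-\varepsilon M/2)$, which is negligible. By (\ref{reverse}) there is thus a real polynomial $f$ of weight at most $M$, invariant under rotation of the spectrum, such that
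\begin{equation}
\|\mu-f\cdot{\rm CUE}\|_{TV}\le3N^{-D},\qquad \|f\|_{L^2({\rm CUE})}=\|f\|_{L^2(\gamma)}\le e^M .
\label{suff}
\end{equation}
In other words, all the non-universal information in the spectrum is carried by its first $M$ traces.

To identify $f$, we restrict $\gamma$ to these $M$ variables. Let $\pi$ and $\pi_0$ be their laws for $U$ and for the CUE, and let $\gamma_\theta$ be the Gaussian law with variances $t\theta_t$. Johansson and Lambert \cite{JL} proved a bound which implies $\|\pi_0-\gamma\|_{TV}\le e^{-\sqrt N}$ for $M\le N^{1/4}$ and large $N$. By (\ref{suff}) and the Cauchy-Schwarz inequality, $f\pi_0-f\gamma$ is then negligible, and $\|\pi-f\gamma\|_{TV}\le4N^{-D}$.

We compare $\pi$ with $\gamma_\theta$ by Stein's method, which was applied to traces of the CUE in Ref.~\cite{DS}. Use (\ref{SD}) with $w=U^t$, $t\le M$, and with $\psi$ a function of the $M$ traces. By (\ref{return}) and concentration, the only terms of order $n$ are the first cut and the derivative with respect to $\bar p_t$. Hence
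\begin{equation}
\E[p_t\psi]=t\theta_t\,\E[\partial_{\bar p_t}\psi]+O(T^C/N)\,\|\psi\|_{C^1}.
\label{stein}
\end{equation}
Let ${\cal L}=\sum_t(2t\theta_t\partial_{p_t}\partial_{\bar p_t}-p_t\partial_{p_t}-\bar p_t\partial_{\bar p_t})$ be the Ornstein-Uhlenbeck generator of $\gamma_\theta$. For $|\psi|\le1$, the first and second derivatives of $e^{s{\cal L}}\psi$ are at most $T^Ce^{-s}(1+1/s)$. By (\ref{stein}) and its conjugate, $\E e^{s{\cal L}}\psi$ therefore changes by at most $T^C/N$ between $s=e^{-2M}$ and $s=\infty$. For $s\le e^{-2M}$ we replace $\pi$ by $f\gamma$. The density of ${\cal L}^*(f\gamma)$ relative to $\gamma$ is obtained from $f$ by differentiations and multiplications by coordinates, so its $L^2(\gamma)$ norm is at most $T^Ce^M$. The change over this initial interval is thus negligible, and
\begin{equation}
\|f\gamma-\gamma_\theta\|_{TV}\le T^C/N .
\label{clt}
\end{equation}

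Finally, let
\[
G=\frac{d\gamma_\theta}{d\gamma}=\prod_{t\le M}\theta_t^{-1}\exp\Big[\Big(1-\frac1{\theta_t}\Big)\frac{|p_t|^2}t\Big].
\]
The CUE satisfies $\E\exp(\sum g_tp_t+{\rm c.c.})\le\exp\sum t|g_t|^2$ \cite{JL,Simon}, and $\gamma$ satisfies this with equality. Averaging over Gaussian $g_t$ and using $\theta_t\le k$, we find that the integral of $G^{1+1/k}$ is at most $(k/\theta_*)^{2M}$ under both $\pi_0$ and $\gamma$. By H\"older's inequality, $G\pi_0-G\gamma$ is negligible. So (\ref{clt}) gives $\|(f-G)\cdot{\rm CUE}\|_{TV}\le T^C/N$. It also follows that $G\cdot{\rm CUE}$ has mass one up to a negligible error. The terms $t>M$ in (\ref{gas}) are uniformly negligible, since $|\theta_t-1|\le k2^{-\lfloor t/\tau\rfloor}$. Together with (\ref{suff}), this proves (\ref{main}).

We proceed to the correlators (\ref{corr}). Integrated against a bounded test function, $R_r^\circ$ is the mean of a statistic of size $O(N^r)$. Taking $D>r+1$ in (\ref{suff}), we may calculate it in the measure $f\cdot{\rm CUE}$.

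Put $g(z)=\sum_{t\le M}g_tz^t$ and $h(x)=2\,{\rm Im}\,g(e^{ix})$, and multiply the CUE by $\exp(\sum g_tp_t+{\rm c.c.})$. The unnormalized correlator $R_r^\circ$ of this ensemble is
\begin{equation}
\exp\Big(\sum_tt|g_t|^2\Big)\,\Phi_x[h],
\label{tilt}
\end{equation}
up to terms of weight greater than $N$ in its Taylor series in $g_t,\bar g_t$. To see this, replace $e^{-g(z)}$ by its Taylor polynomial $A(z)$ of degree $N$, which changes only such terms. For small $g$ the one-body weight $|A|^{-2}$ is of Bernstein-Szeg\H{o} type \cite{Simon}. Its $N$th orthonormal polynomial is $z^N\overline{A(1/\bar z)}$, and its $N\times N$ Toeplitz determinant equals the strong Szeg\H{o} limit. The Christoffel-Darboux formula then gives the kernel (\ref{kernel}), with $N$ added on the diagonal.

Let $\Psi_x(p)$ be $\Phi_x[h]$ evaluated at $g_t=\bar p_t/t$ and Wick ordered with respect to $\gamma$. Under $\gamma$, the same exponential factor shifts $\bar p_t/t$ by $g_t$, so the weighted integral of $\Psi_x$ is also (\ref{tilt}). Comparing Taylor coefficients, we see that the correlator of $f\cdot{\rm CUE}$ is exactly $\int f\Psi_x\,d\gamma$.

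Wick ordering multiplies each exponential by at most $(eM)^{r^2}$. For separated points, therefore, $|\Psi_x|\le T^{C_r}(1+\max|p_t|)^r$, with $C_r$ depending only on $r$. The region $\max|p_t|>M^3$ contributes negligibly under $|f|\gamma$ and under $\gamma_\theta$. By (\ref{clt}) we may replace $f\gamma$ by $\gamma_\theta$, with an error $T^{C_r}/N$. In $\int\Psi_x\,d\gamma_\theta$, Wick ordering subtracts the covariance of $\gamma$ from that of $\gamma_\theta$. What is left is $2\sum_{t\le M}(\theta_t-1)t^{-1}\cos t(x-y)$, which is (\ref{cov}) up to a negligible tail. This proves (\ref{corr}) for separated points.

For $r=2$, put $\varphi=x_1-x_2$ and $\tilde h=h(x_1)-h(x_2)$. The only singular term of $\Psi_x$ is
\[
-\frac{1-{\rm Re}\,(e^{iN\varphi}:\!e^{i\tilde h}\!:)}{2\sin^2(\varphi/2)} .
\]
The constant part of $:\!e^{i\tilde h}\!:$ gives the CUE term, which is at most $N^2$, and $\int f\,d\gamma=1+O(N^{-D})$. The linear part $i\tilde h$ has zero mean in both measures, by rotation invariance. The remainder is at most $T^C(1+\max|p_t|)^2\sin^2(\varphi/2)$, which cancels the singularity. So no separation is needed, and the proof is complete.

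Let us now examine the consequences. For $r=2$, Eq.~(\ref{corr}) reads
\begin{equation}
R_2-N^2=-2\,\partial_\varphi^2\ln|\zeta(e^{i\varphi})|-\frac{1-{\cal D}(\varphi)\cos N\varphi}{2\sin^2(\varphi/2)},\qquad
{\cal D}(\varphi)=\left|\frac{\zeta(e^{i\varphi})}{\zeta(1)}\right|^2 .
\end{equation}
This is the formula of Ref.~\cite{AAA}, written for maps. The interpretation of ${\cal D}$ as a Gaussian average over the level counting function goes back to Ref.~\cite{BK}. Let $B_j$ be the Fourier coefficients of $[{\cal D}(\varphi)-1]/[4\sin^2(\varphi/2)]$. Uniformly in all integers $t\ge1$, the structure factor is
\begin{equation}
\E|\Tr U^t|^2=\min(t,N)+t(\theta_t-1)+B_{t-N}+B_{t+N}+O(N^{-1+\delta}).
\end{equation}
For fixed $P$, the corrections decay exponentially away from $t=0$ and from the Heisenberg time $t=N$.

The joint law answers questions that no fixed set of correlators can. The proof shows that $\|\mu-{\rm CUE}\|_{TV}=\|\gamma_\theta-\gamma\|_{TV}+O(N^{-1+\delta})$. The Hellinger affinity of these two Gaussian laws is $\prod_t2\sqrt{\theta_t}/(1+\theta_t)$. In terms of the classical quantity $\Sigma=\sum_t\ln^2\theta_t$, there are three regimes. (I) If $\Sigma\to0$, and only then, the whole spectrum is asymptotically indistinguishable from that of the CUE. (II) If $\Sigma$ stays bounded, the relative entropies of the two Gaussian laws are bounded. Then an event has probability tending to one for $U$ if and only if it does for the CUE. Statements of this type about extreme gaps, rigidity, or the maximum of the characteristic polynomial carry over without further work. (III) If $\Sigma\to\infty$, a single spectrum can be told from the CUE with probability tending to one.

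Quantized Markov maps \cite{PTZ} provide examples. Fix a primitive directed graph that has a loop and has $q\ge2$ edges entering and leaving each vertex, with adjacency matrix $\Gamma$. Take the paths of a given length as a basis. Let $V$ delete the first edge of a path and append a new last edge, with amplitudes given by the $q\times q$ Fourier matrix. Let a cell fix $l$ consecutive edges in the middle of the path. Then $k$ is proportional to $q^l$, and $\tau\le l+O(1)$. Moreover $\theta_t=q^{-t}\Tr\Gamma^t$, which is bounded below and is the sum of the inverse expansion factors over the points of period $t$. Our results therefore hold with cells whose size is a power of $1/N$. They give
\[
\det(1-zP)=\prod_p\big(1-z^{T_p}/|\Lambda_p|\big),
\]
where $p$ runs over primitive orbits of period $T_p$ and expansion factor $\Lambda_p$. A graph with one vertex gives the baker's map in the Walsh quantization. There $\theta_t=1$ for all $t$, and the entire noisy spectrum is within $N^{-1+\delta}$ of the CUE.

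In summary, the levels of a mixing quantum map with noise inside small cells form the Coulomb gas (\ref{gas}), and the PF determinant fixes their correlators of every order. The two-point formula of Ref.~\cite{AAA} is the first member of this family. The results are restricted to the unitary class and to the average over the noise, and they say nothing about an individual deterministic map. For a general smooth map, whether $\det(1-zP)$ approaches the dynamical zeta function as the cells shrink is a separate, purely classical question, which we have not addressed.

\end{document}
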